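\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}
\newtheorem{pb}{Problem}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\sm}{\setminus}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cV}{{\mathcal V}}

\begin{document}
\title{Gromov--Witten classes of matroids in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct Gromov--Witten classes in every genus on the Chow ring of
an arbitrary loopless matroid or polymatroid. The quantum product is
generically semisimple, and for a complex arrangement the classes are
those of the wonderful model. The construction glues solutions of the
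WDVV equations along a common blow-down.
\end{abstract}
\maketitle
\pagestyle{plain}

\section{Introduction}

The cohomology ring of the wonderful model of a complex arrangement
depends only on the underlying matroid \cite{DP,FY}. Its presentation
makes sense for every matroid, and the resulting {\em Chow ring} has
Poincar\'e duality even when no arrangement exists \cite{AHK}.

Ranganathan and Usatine \cite{RU} proved that the genus 0
Gromov--Witten invariants of a wonderful model also depend only on the
matroid. They predicted that the Chow ring of every matroid has a
canonical quantum deformation, and they raised the problem of defining
Gromov--Witten theory without a realization. Their method, the quantum
Lefschetz principle, is special to genus 0.

For a realizable matroid one can go further by combining known results.
Iritani's blow-up formula \cite{I3} shows that the quantum product is
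generically semisimple, and then the Givental--Teleman formula
\cite{Gi,Te} determines the higher genus classes. Without a realization
three things are missing: the product, its semisimplicity, and the
absence of poles in the Givental--Teleman formula. The last is needed
because the discriminant passes through the point at which the formula
must be expanded.

This paper supplies all three, for polymatroids as well as matroids
(Theorem \ref{main}). The theory is characterized by two requirements.
It is the usual one for a chain of subspaces, whose wonderful model is
toric, and it is compatible with blowing down.

After stating the problem (section \ref{basic}), we show how a flat
connection in the divisor directions determines a solution of WDVV
(section \ref{recon}). This lets us blow down a solution algebraically
(sections \ref{down} and \ref{twodown}). The main step is to glue two
solutions which have a common blow-down (section \ref{glue}). The glued
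solution is at first Laurent in two Novikov variables, but each of the
two blow-downs excludes the poles in one of them. The same argument
excludes poles in higher genus (section \ref{higher}). Examples are in
section \ref{examples}, and an appendix states the geometric results we
use.

We work with the maximal building set and with absolute invariants. We
do not treat the logarithmic questions of \cite{RU}, and for
non-realizable matroids we do not compare our invariants with the
virtual classes defined there.

\section{The basic problem}
\label{basic}

Let $L$ be a finite lattice with bottom $\hat0$ and top $\hat1$, and let
$r\colon L\to\Z$ be strictly increasing and submodular, with
$r(\hat0)=0$. These are exactly the lattices of flats of loopless
polymatroids. Put $n=r(\hat1)-1$. The Chow ring $A=A(L)$ is generated
over $\Q$ by classes $x_F$, $F\ne\hat0$, of degree 1. With
$h_G=-\sum_{H\ge G}x_H$ and the convention $x_{\hat0}=1$, the relations
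are
\begin{equation}
\label{rel}
x_Fx_G=0\quad(F,G\text{ incomparable}),\qquad
x_Fh_G^{r(G)-r(F)}=0\quad(F<G).
\end{equation}
By \cite{PP,CHLSW}, $A$ is Gorenstein, with socle spanned by
$\pt=h_{\hat1}^n$. Set $\int\pt=1$ and $(a,b)=\int ab$. The anticanonical
class is $\kappa=h_{\hat1}-\sum_{F\ne\hat0}(r(F)-1)x_F$. We note that
\begin{equation}
\label{join}
x_Fh_G=x_Fh_{F\vee G}\quad\text{for incomparable }F,G.
\end{equation}

Call $F$ {\em removable} if $F\ne\hat1$ and $F$ covers exactly one
element $F^-$. Then $L\sm F$ is closed under joins, so it is a lattice on
which $r$ is submodular. Put $e_F=r(F)-r(F^-)$ if $F^-\ne\hat0$, and
$e_F=r(F)-1$ otherwise.

\begin{lm}
\label{ring}
Let $F$ be removable and $A'=A(L\sm F)$.
\begin{enumerate}
\item[(a)] The map $h_G\mapsto h_G$ embeds $A'$ in $A$. It sends
$x_{F^-}$ to $x_{F^-}+x_F$ if $F^-\ne\hat0$, and fixes the other $x_G$.
We have $h_F+x_F\in A'$ and $\kappa=\kappa'-e_Fx_F$.
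\item[(b)] $x_F\cdot(A')^k=0$ for $k\ge n-e_F$.
\item[(c)] The orthogonal complement of $A'$ in $A$ is
$\sum_{j=1}^{e_F}x_F^jA'$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) The two descriptions of the map agree. The only relation needing
comment is $x_Fh_G^{r(G)-r(F^-)}=0$ for $G>F^-$ incomparable with $F$. It
follows from (\ref{join}), since
$r(F\vee G)-r(F)\le r(G)-r(F^-)$. The map is injective because it is
nonzero on the socle. The two formulas follow from the definitions.

(b) Modulo the annihilator of $x_F$, the ring $A'$ is generated by two
families. The $x_G$ with $G>F$ satisfy the relations of the interval
$[F,\hat1]$ with rank $r-r(F)$. If $F^-\ne\hat0$, the $x_G$ with $G<F^-$,
together with $-h_{F^-}$ as top generator, satisfy the relations of
$[\hat0,F^-]$. The socle degrees add up to $n-e_F-1$.

(c) By (a), the relation $x_{F^-}h_F^{r(F)-r(F^-)}=0$ is, up to sign, a
monic equation of degree $e_F+1$ for $x_F$ over $A'$. So $A'$ and the
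stated sum span $A$. They are orthogonal by (b).
\end{proof}

Removing an element of rank 1 changes neither $A$ nor $\kappa$. Leaving
aside the case of a point, we therefore assume that $r(F)\ge2$ for all
$F\ne\hat0$. Then the $h_F$ form a basis of $A^1$. A {\em curve class} is
a linear form $\beta$ on $A^1$ with all $\beta(h_F)\in\Z_{\ge0}$. Write
$q^\beta=\prod q_F^{\beta(h_F)}$ and $\deg q^\beta=\beta(\kappa)$. For
removable $F$, Lemma \ref{ring} gives $\deg q_F=e_F>0$.

A {\em realization} of $L$ is a family of linear subspaces
$Z_F\subset\bP^n_\C$ of codimension $r(F)$ with
$Z_F\cap Z_G=Z_{F\vee G}$. Its wonderful model has cohomology ring $A$.

\begin{pb}
\label{prob}
For $2g-2+k>0$ and each curve class $\beta$, construct maps
$\Omega_{g,k,\beta}\colon A^{\otimes k}\to H^*(\Mb_{g,k},\Q)$ with the
following properties {\rm (cf.\ \cite{KM})}.
\begin{enumerate}
\item The series $\Omega_{g,k}=\sum_\beta q^\beta\Omega_{g,k,\beta}$ form
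a cohomological field theory with unit $1$ for the pairing of $A$, and
$\Omega_{0,3,0}(a,b,c)=\int abc$.
\item $\Omega_{g,k,\beta}(a_1,\ldots,a_k)$ has complex degree
$\sum\deg a_i+(g-1)n-\beta(\kappa)$.
\item For $\xi\in A^1$, forgetting the last point pushes
$\Omega_{g,k+1,\beta}(\ldots,\xi)$ forward to
$\beta(\xi)\,\Omega_{g,k,\beta}(\ldots)$.
\item For every realization of $L$, these are the Gromov--Witten classes
of the wonderful model.
\end{enumerate}
\end{pb}

\section{Reconstruction from a connection}
\label{recon}

All rings are graded, and a power series is a finite sum of homogeneous
series. Fix a homogeneous basis $\{T_a\}$ of $A$, and put
$t=\sum t_aT_a$ with $\deg t_a=1-\deg T_a$. Let $\partial_b$ be the
derivative in $t$ along $b\in A$. Let $\deg z=1$.

A {\em base} is a domain $O=K[[y]]$, with $K$ a $\Q$-algebra and $y$ a
finite set of variables, on which a $\Q$-vector space $\Xi$ acts by
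commuting continuous derivations $\delta_\xi$ of degree 0. Each
$\delta_\xi$ must preserve $K$ and multiply each $y_i$ by a rational
number, and a distinguished $\epsilon\in\Xi$ must act as
$\sum y_i\,\partial/\partial y_i$. We are also given a linear map
$\Xi\to A^1$, $\xi\mapsto\bar\xi$. In practice the $\delta_\xi$ are the
logarithmic derivations of the variables in use. When we adjoin an
auxiliary variable, its logarithmic derivation joins $\Xi$, with
$\bar\xi=0$. When we reduce modulo Novikov variables we keep $\Xi$.

A {\em product} $\Phi$ over $O$ is a homogeneous, commutative and
associative multiplication $\star$ on $A\otimes O[[t]]$, with unit 1,
such that for $a,b,c\in A$
$$(a\star b,c)=(a,b\star c),\qquad
\partial_a(b\star)=\partial_b(a\star),\qquad
\delta_\xi(b\star)=\partial_{\bar\xi}(b\star).$$
It is {\em finite} if the coefficient of each monomial in $y$ and in the
$t_a$ with $\deg T_a\le1$ is polynomial in the other $t_a$. The
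multiplication of $A$ itself is a product, denoted $\cl$.

A {\em solution for $L$} is a product over $\Q[[q]]$ which reduces to
$\cl$ at $q=0$. Here $\Xi=A^1$, $\bar\xi=\xi$ and
$\delta_\xi q^\beta=\beta(\xi)q^\beta$. This is the same as a solution of
WDVV obeying the genus 0 axioms. It is finite by homogeneity.

A {\em connection} is a graded free $O[[z]]$-module $V$ of finite rank,
with commuting operators $D_\xi$ of degree 1 and a perfect pairing of
degree $-n$. The pairing is linear in the second argument, exchanging
the arguments replaces $z$ by $-z$, and
$$D_\xi(fv)=z\delta_\xi(f)v+fD_\xi v,\qquad
z\delta_\xi(v,w)=(v,D_\xi w)-(D_\xi v,w).$$
A {\em deformation} of a connection $V_0$ over $K$ is a connection $V$
over $K[[y]]$ with an identification $V/yV=V_0$.

A product $\Phi$ and an element $\tau\in A\otimes O$ of degree 1 give a
connection
$$V_\Phi(\tau)=A\otimes O[[z]],\qquad
D_\xi=z\delta_\xi+(\bar\xi+\delta_\xi\tau)\star_{t=\tau},$$
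provided that $\tau\equiv0$ modulo $y$, or that $\Phi$ is finite and
$\tau$ reduces to an element of $A^{\ge2}\otimes K$. In particular
$V_\Phi(t)$ is a connection over $O[[t]]$.

Consider a connection $V_0=A\otimes K[[z]]$ with the pairing of $A$ and
with $D_\xi=z\delta_\xi+C^0_\xi$. Suppose that the $C^0_\xi$ are
independent of $z$, that $C^0_\epsilon$ is nilpotent, and that there are
monomials $P_b$ for which the vectors $P_b(C^0)1$ form a basis of
$A\otimes K$. We call $V_0$ {\em initial} in either of two cases:
\begin{enumerate}
\item[(I)] $C^0_\xi1=\bar\xi$ for all $\xi$; here we put $\tau_0=0$;
\item[(II)] $V_0=V_\cl(\tau_0)$ with $\tau_0\in A^{\ge2}\otimes K$.
\end{enumerate}

For a ring generated by divisors, Kresch \cite[Theorem 1]{Kr} proved that
two-point data extend to a solution of WDVV as soon as the
multiplications by divisors commute at $t=0$. We need the following
variant. Its proof combines the framing argument of \cite{I2,HYZZ} with
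the unfolding argument of \cite{HM,Re}.

\begin{pr}
\label{strong}
Let $V$ be a deformation of an initial connection. There are a unique
product $\Phi$, finite in case {\rm (II)}, a unique $\tau\equiv\tau_0$
modulo $y$, and a unique isomorphism of deformations
$V\cong V_\Phi(\tau)$.
\end{pr}

\begin{proof}
Lift the basis of $V_0$ and write $D_\xi=z\delta_\xi+C_\xi$. A subscript
$k$ denotes the part of order $k$ in $y$. For $k>0$ the inverse of
$\ell_k=zk+\operatorname{ad}C^0_\epsilon$ is a polynomial in $z^{-1}$
without constant term. A change of basis $1+g$, with $g$ of order $k$,
adds $\ell_kg$ to $(C_\epsilon)_k$. Exactly one $g$ makes the result
independent of $z$, namely minus the part of $\ell_k^{-1}(C_\epsilon)_k$
with nonnegative powers of $z$. So there is a unique lift in which
$C_\epsilon$ is independent of $z$.

Use this basis and induct on $k$. The equation $[D_\epsilon,D_\xi]=0$
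shows that $\ell_k(C_\xi)_k$ has degree at most 1 in $z$, so $(C_\xi)_k$
is independent of $z$. Write the pairing as $(a,Gb)$. Its flatness along
$\epsilon$ shows that $\ell_kG_k$ is independent of $z$, so $G_k=0$. Thus
the $C_\xi$ are self-adjoint, they commute, and
$\delta_\xi C_\eta=\delta_\eta C_\xi$. It follows that
$C_\xi1=\bar\xi+\delta_\xi\tau$ for a unique $\tau\equiv\tau_0$, given by
$\tau_k=(C_\epsilon1)_k/k$.

Next adjoin the coordinates $s_a$ of a point $s\in A$, one at a time. We
extend the operators, and add an operator $C_a$ for $\partial/\partial s_a$
with $C_a1=T_a$, keeping the three properties just listed. There is no
choice: $C_a$ must be the combination $X=\sum f_bP_b(C)$ with $X1=T_a$,
and for each derivation $\theta$ already present we must have
$\partial C_\theta/\partial s_a=\theta X$. This system has a unique
solution, order by order in $s_a$. It preserves the equations
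$\theta C_{\theta'}=\theta'C_\theta$ and the vectors $C_\theta1$, and
$$\frac{\partial}{\partial s_a}[C_\theta,C_{\theta'}]
=\theta[X,C_{\theta'}]-\theta'[X,C_\theta].$$
Hence commutativity modulo $s_a^j$ implies commutativity modulo
$s_a^{j+1}$. Self-adjointness propagates in the same way.

In case (II), give weight $j$ to an endomorphism of $A$ of degree $j$,
weight $1-\deg T_a$ to $s_a$, weight $n+1$ to each $y_i$, and weight 0 to
$K$. At the start all terms of $C_\xi$ have weight at least 1. The
recursion preserves this and produces a $C_a$ of weight at least
$\deg T_a$. These lower bounds give finiteness.

We may therefore define $T_a\star$ to be $C_a$ at $s=t-\tau$. An operator
commuting with the $C_\xi$ is determined by its value on 1. This gives
commutativity, associativity, and
$C_\xi=(\bar\xi+\delta_\xi\tau)\star$. The equations for a product follow
from this and the chain rule. Conversely, for any $\Phi$ and $\tau$ as in
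the statement, $V_\Phi(\tau+s)$ is the extension just constructed. This
proves uniqueness.
\end{proof}

We call $\Phi$ {\em the product of $V$}. By uniqueness it commutes with
base change. It is killed by $\delta_\xi$ whenever $\bar\xi=0$, so
{\em it does not depend on auxiliary variables}.

Let $\widetilde K$ be $K$ with an auxiliary variable $u$ of degree 0
adjoined. If $K$ is a ring of power or Laurent series, we adjoin $u$ to
the coefficients. A deformation of $V_0$ over $\widetilde K[[y]]$ is a
{\em homotopy} between its specializations at $u=0$ and $u=1$. Write
$\sim$ for the equivalence relation generated by homotopies. Two
deformations of an initial connection are equivalent if and only if they
have the same product. Indeed, the product does not depend on $u$, and
$V_\Phi((1-u)\tau+u\tau')$ joins $V_\Phi(\tau)$ to $V_\Phi(\tau')$.

We also need a form of spectral decomposition (cf.\ \cite{HYZZ}).

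\begin{lm}
\label{split}
Suppose that $V/(y,z)V$ is the sum of two free $K$-modules, with $D_\xi$
nilpotent on the first and invertible on the second. This lifts to an
orthogonal decomposition of the connection $V$. The decomposition
commutes with base change, and is preserved by continuous maps commuting
with $D_\xi$.
\end{lm}

\begin{proof}
The Fitting decomposition into $\ker D_\xi^k$ and
$\operatorname{im}D_\xi^k$, $k\gg0$, passes to extensions. So it exists
on each $V/(y,z)^NV$, and we take the limit. The summands are submodules
because $[D_\xi,f]=z\delta_\xi f$ and $z\delta_\xi$ is topologically
nilpotent. They are free because their reductions are. They are
orthogonal because
$(v,D_\xi^kw)=\sum_j\binom kj(z\delta_\xi)^j(D_\xi^{k-j}v,w)$.
\end{proof}

Suppose that an initial connection is decomposed in this way. Applying
the lemma to homotopies, we see that {\em two deformations have the same
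product if and only if their corresponding summands are equivalent}.
Equivalence of one pair of summands can be tested after enlarging $K$:
add the same complement to both, and compare products.

\section{Blowing down}
\label{down}

Let $S$ consist of one or two removable elements, and put $A'=A(L\sm S)$.
By Lemma \ref{ring}, the span $X$ of the $x_F$, $F\in S$, is the
orthogonal complement of $(A')^{n-1}$ in $A^1$. Let $\xi\mapsto\bar\xi$ be
the projection onto $(A')^1$ along $X$. For a curve class $\beta'$ of
$L\sm S$, let $Q^{\beta'}$ be the Laurent monomial $q^\beta$ with
$\beta(\xi)=\beta'(\bar\xi)$. This substitution preserves degrees, since
$\bar\kappa=\kappa'$. Removing two elements in succession gives the same
substitution as removing them together.

Let $y=\{q_G\mid G\notin S\}$. Let $K_S$ be the graded field obtained by
inverting the nonzero homogeneous elements of $\Q[q_F\mid F\in S]$. Each
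$Q_G$ is $q_G$ times a unit of $K_S$, and $\Q[[Q]]$ is the subring of
$K_S[[y]]$ killed by all $\delta_x$, $x\in X$. In this way we regard
products and connections for $L\sm S$ as defined over $K_S[[y]]$.

Let $\Phi$ be a solution for $L$. Modulo $y$ we have
$\partial_{h_G}\star=0$ for $G\notin S$. So all derivatives of $h_G\star$
vanish, and it equals its value at $q=0$. Hence
\begin{equation}
\label{classical}
b\star a\equiv ba,\qquad\partial_b(a\star)\equiv0\pmod y
\qquad(b\in A',\ a\in A).
\end{equation}

Let $B_S$ be the algebra $(A\otimes K_S,\star)$ at $y=t=0$. It is
generated by $A^1$, because $\deg q_F>0$ for $F\in S$. The class $\pt$ is
killed by $A^1$. So $B_S$ has a unique local factor $B_S^\circ$ on which
$A^1$ is nilpotent. This factor contains $\pt$, and therefore
$A'\otimes K_S$ injects into it. We call $\Phi$ {\em $S$-contractible} if
$\dim B_S^\circ=\dim A'$.

\begin{lm}
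\label{face}
For each removable $F$ there is a number $a_F\in\Q$ such that the
following hold in $B_S$ whenever $F\in S$.
\begin{enumerate}
\item[(a)] $x_{F^-}\star h_F^{\star(r(F)-r(F^-))}=\pm a_Fq_Fx_F$.
\item[(b)] If $S=\{F\}$, or $S=\{F,G\}$ with $G$ incomparable to $F$, then
$$x_F^{\star j}=x_F^j\quad(j\le e_F),\qquad
x_F^{\star(e_F+1)}=x_F^{e_F+1}+a_Fq_Fx_F.$$
In the second case $x_F\star x_G=0$.
\end{enumerate}
The solution is $F$-contractible if and only if $a_F\ne0$. If $a_F=0$, it
reduces to $\cl$ modulo the $q_G$, $G\ne F$.
\end{lm}

\begin{proof}
A $\star$-product of $k\ge1$ divisors pairs to zero with $\pt$, so it has
no component in $A^0$. Hence it has no term divisible by $q_F$ if
$k\le e_F$, and only a term $q_F\gamma$, $\gamma\in A^1$, if $k=e_F+1$. To
find $\gamma$ we may take $S=\{F\}$. By (\ref{classical}) it suffices to
treat $x_F^{\star(e_F+1)}$. Its pairing with $b\in A'$ is
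$(x_F^{e_F},x_Fb)$, so $\gamma$ is orthogonal to $A'$, and
$\gamma=a_Fx_F$.

At $q_F=0$, all factors but at most one in each product of (a) and (b) act
classically, by (\ref{classical}). This proves the formulas involving
$a_F$. It also shows that $x_F\star x_G$ is divisible by $q_Fq_G$. So this
product lies in $A^0$, and it vanishes.

Now let $S=\{F\}$. If $a_F\ne0$, then (a) shows that in $B_S^\circ$ the
class $x_F$ is a multiple of an element of $A'$ of positive degree. So
$B_S^\circ=A'\otimes K_S$ by Nakayama's lemma. If $a_F=0$, then (b) shows
that $\star$ is classical at $y=t=0$. It is then classical at $y=0$ for
all $t$, by the uniqueness in Proposition \ref{strong}.
\end{proof}

Suppose that $\Phi$ is $S$-contractible. A general $\xi\in A^1$ is
invertible on the complement of $B_S^\circ$. Lemma \ref{split} then splits
$V_\Phi(0)$ over $K_S[[y]]$ into a {\em main} summand, lifting
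$B_S^\circ$, and an {\em exceptional} summand. The same holds for
$V_\Phi(t)$.

\begin{lm}
\label{mainsum}
Modulo $y$, the main summand is isomorphic to the connection
$V_\cl(\tau_0)$ of $A'$, for a unique
$\tau_0\in(A')^{\ge2}\otimes K_S$. The isomorphism is unique up to sign.
\end{lm}

\begin{proof}
Modulo $y$ the operators $D_\xi$, $\xi\in(A')^1$, are classical
multiplications. They make the main summand a free module over
$A'\otimes K_S[[z]]$, generated by the projection $v$ of 1. For $x\in X$
write $D_xv=\alpha_xv$. This vector is the projection of $x$, so it is
killed by $(A')^{\ge n-1}$. Hence
$\alpha_x\in(A')^{\ge2}\otimes K_S[[z]]$.

The form $\alpha$ is closed, and its coefficients in $K_S$ have negative
degree. By Euler's formula $\alpha_x=\delta_x(\tau_0+zg)$, with
$\tau_0\in(A')^{\ge2}\otimes K_S$ and
$g\in(A')^{\ge2}\otimes K_S[[z]]$. Then $w=e^{-g}v$ satisfies
$D_\xi w=(\bar\xi+\delta_\xi\tau_0)w$.

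For $b\in A'$ the pairing $(w,bw)$ is killed by all $\delta_\xi$ and has
degree $\deg b-n$. So it vanishes if $\deg b<n$. Since $\pt$ lies in the
main summand, $(w,\pt\,w)=(1,\pt)=1$. Thus $b\mapsto bw$ is an isomorphism
as required.

Another isomorphism has a generator $pw$, with $p$ a unit of degree 0 and
$z\delta_\xi p=\delta_\xi(\tau_0'-\tau_0)p$. Setting $z=0$ gives
$\tau_0'=\tau_0$. Then $p$ is a scalar, and $p^2=1$.
\end{proof}

By Proposition \ref{strong}, the main summand has a product on $A'$. This
product is killed by $\delta_x$ for $x\in X$, and it is classical modulo
$y$. So it is a solution for $L\sm S$. We call it the {\em blow-down}
$\Phi\dn S$. It can be recognized as follows.

\begin{lm}
\label{recog}
Let $K=\C[q_F^{\pm1/m}]$ if $S=\{F\}$, and $K=\Q[q_F^{\pm1}]((q_G))$ if
$S=\{F,G\}$. Let $\Phi$ and $\Psi$ be solutions for $L$ and $L\sm S$.
Suppose that over $K[[y]]$ the connection $V_\Phi(0)$ has a direct summand
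$V_\Psi(\tau)$, where $\tau$ reduces to an element of
$(A')^{\ge2}\otimes K$. Then $\Phi$ is $S$-contractible and
$\Phi\dn S=\Psi$.
\end{lm}

\begin{proof}
Modulo $(y,z)$ the summand is a factor of $B_S\otimes K$ on which $A^1$ is
nilpotent. This factor must be $B_S^\circ\otimes K$, so $\Phi$ is
$S$-contractible and the summand is the main one. The uniqueness
statements of Lemma \ref{mainsum} and Proposition \ref{strong} hold over
$K$, and give $\Phi\dn S=\Psi$.
\end{proof}

\section{Two blow-downs}
\label{twodown}

\begin{pr}
\label{trans}
Let $F\ne G$ be removable, let $S=\{F,G\}$, and let $\Phi$ be an
$F$-contractible solution for $L$.
\begin{enumerate}
\item[(a)] $\Phi$ is $S$-contractible if and only if $\Phi\dn F$ is
$G$-contractible. In that case $\Phi\dn S=(\Phi\dn F)\dn G$.
\item[(b)] If these conditions hold and $F\ne G^-$, then $\Phi$ is
$G$-contractible.
\end{enumerate}
\end{pr}

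\begin{proof}
(a) Put $\Phi'=\Phi\dn F$, $A'=A(L\sm F)$, $A''=A(L\sm S)$ and
$I=(A'')^{\ge n-1}$. Let $y=\{q_H\mid H\notin S\}$, let $p$ be the Novikov
variable of $G$ for $L\sm F$, and let
$K=\Q[q_F^{\pm1}]((p))=\Q[q_F^{\pm1}]((q_G))$.

The main summand for $F$ is $V_{\Phi'}(\tau)$, with
$\tau\in A'\otimes\Q[q_F^{\pm1}][[p,y]]$. Modulo $y$ its inclusion is
$A''$-linear, by (\ref{classical}). For $b\in I$ and $x\in X$ we have
$bx=0$, so $bD_x=0$ modulo $(y,z)$. On the summand this says that
$\delta_x(b\tau)\equiv0$ modulo $y$. As $b\tau\equiv0$ modulo $(p,y)$, we
get $I\tau\equiv0$ modulo $y$. In other words, the components of $\tau$ in
$(A')^0$ and $(A')^1$ vanish modulo $y$.

Suppose that $\Phi'$ is not $G$-contractible. Then it is classical modulo
$y$, by Lemma \ref{face}. So $A^1$ acts nilpotently on $V_{\Phi'}(\tau)$
modulo $(y,z)$, and $\dim B_S^\circ\ge\dim A'>\dim A''$.

Suppose instead that $\Phi''=\Phi'\dn G$ exists. By Proposition
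\ref{strong}, with $t$ auxiliary, the main summand of $V_{\Phi'}(t)$ is
$V_{\Phi''}(\sigma(t))$ for some $\sigma(t)$. Modulo $z$ its inclusion
intertwines $(\partial\sigma/\partial t_a)\star$ with $T_a\star$. Since
$bT_a\in A''$ for $b\in I$, we get $b\,\partial\sigma/\partial t_a\equiv
bT_a$, and hence $b\sigma(t)\equiv bt$, modulo $y$.

We may substitute $t=\tau$ in this decomposition. To see this, take a
homogeneous series over $\Q[p^{\pm1}]$ in $z$, $t$ and the other Novikov
variables of $L\sm F$. Fix the exponents of $z$, of those Novikov
variables, and of the coordinate along $(A')^0$. Then the exponent of $p$
is bounded below, and it tends to infinity with the degree in the
coordinates along $(A')^{\ge2}$. The other coordinates are sent into the
ideal $(y)$. So the substitution converges in $K[[y,z]]$.

We obtain a summand $V_{\Phi''}(\sigma(\tau))$ of $V_\Phi(0)$ over
$K[[y]]$, with $I\sigma(\tau)\equiv0$ modulo $y$. Now apply Lemma
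\ref{recog}.

(b) Suppose $a_G=0$, and let $\chi$ be a $K_S$-algebra map from $B_S$ to a
field. It kills $h_H$ for $H\notin S$. By Lemma \ref{ring}(a), the
coefficient of $h_F$ in $x_H$ is $-1$ for $H=F$, is $1$ for $H=F^-$, and
is $0$ otherwise; likewise for $G$.

We claim that $\chi(h_G)=0$. If $G^-=\hat0$ this is Lemma \ref{face}(a).
Otherwise, since $F\ne G^-$, we have $\chi(x_{G^-})=\chi(h_G)$, except
that $\chi(h_F)$ must be added when $F^-=G^-$. In that case $F$ and $G$
are incomparable, and $\chi(h_F)\chi(h_G)=0$ by Lemma \ref{face}(b). So
Lemma \ref{face}(a) again gives the claim.

Lemma \ref{face}(a) for $F$ now gives
$\chi(h_F)^{e_F+1}=\pm a_Fq_F\chi(h_F)$. The eigenvalues of $h_F\star$ are
thus algebraic over $\Q(q_F)$, so its characteristic polynomial does not
involve $q_G$. Its generalized kernel is $B_S^\circ$. Setting $q_G=0$, we
find $\dim B_S^\circ=\dim A'$, a contradiction.
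\end{proof}

\section{The existence theorem}
\label{statement}

A chain is realized by a flag of coordinate subspaces, and its wonderful
model is a projective toric manifold.

\begin{tm}
\label{main}
There is a unique way to assign a solution $\Phi_L$ to every $L$ so that
\begin{enumerate}
\item[(i)] if $L$ is a chain, $\Phi_L$ is the quantum product of its toric
wonderful model;
\item[(ii)] for every removable $F$, the solution $\Phi_L$ is
$F$-contractible and $\Phi_L\dn F=\Phi_{L\sm F}$.
\end{enumerate}
Each $\Phi_L$ is generically semisimple. It is the quantum product of a
unique system of classes $\Omega_{g,k,\beta}$ satisfying {\rm (1)--(3)} of
Problem \ref{prob}, and this system also satisfies {\rm (4)}.
\end{tm}

The proof is by induction on the size of $L$. If $L$ is not a chain, it
has two incomparable join-irreducible elements $F_1$ and $F_2$, and these
are removable. Put
$$L_0=L\sm\{F_1,F_2\},\qquad L_1=L_0\cup\{F_1\},\qquad
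L_2=L_0\cup\{F_2\}.$$
The inductive step rests on the following result.

\begin{tm}
\label{gluing}
For $i=1,2$ let $\Phi_i$ be an $F_i$-contractible solution for $L_i$.
Suppose that $\Phi_1\dn F_1$ and $\Phi_2\dn F_2$ are the same solution
$\Phi_0$. Then there is a unique solution $\Phi$ for $L$ which is
$F_1$-contractible and $F_2$-contractible, with $\Phi\dn F_2=\Phi_1$ and
$\Phi\dn F_1=\Phi_2$.
\end{tm}

\section{Proof of the gluing theorem}
\label{glue}

Write $A_i=A(L_i)$, and $x_i,h_i,q_i,e_i$ for the data of $F_i$. Let $y$
be the other Novikov variables. Let $N_i$ be the orthogonal complement of
$A_0$ in $A_i$, and put $J_i=x_iA_i$. Then $N_i\subset J_i$ by Lemma
\ref{ring}. Since $x_1x_2=0$, there is an orthogonal decomposition
$A=A_0\oplus N_1\oplus N_2$.

\smallskip
{\bf Step 1: the connection at $y=0$.}
Let $U_i$ be $V_{\Phi_i}(0)$ modulo the Novikov variables other than
$q_i$. In it $D_{x_i}=z\delta_{x_i}+x_i+M_i$. The operator $M_i$ is
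$A_0$-linear and self-adjoint, and it kills $A_0$, so its image lies in
$N_i$. By Lemma \ref{face} it is determined by the number
$a_i=a_{F_i}\ne0$, and rescaling $q_i$ rescales $a_i$.

Let $W_i(t)$ be the exceptional summand of $V_{\Phi_i}(t)$, let
$W_i=W_i(0)$, and let $W_i^0$ be its reduction. Let $w_i$ and $\tau_i$ be
the generator and the element given by Lemma \ref{mainsum}. The operator
$D_{x_i}$ preserves $J_i$ and acts on the quotient as $z\delta_{x_i}$.
Hence $W_i^0$ has coefficients in $J_i$. By the construction in Lemma
\ref{mainsum}, so do $w_i-1$ and $\tau_i$.

Extend $M_1$ by zero on $N_2$, and $M_2$ by zero on $N_1$. The operators
$z\delta_{x_i}+x_i+M_i$, together with multiplication by $A_0^1$, commute.
They define an initial connection $U$ of type (I) on $A$, over
$\Q[q_1,q_2]$.

Let $U_1(\tau_2)$ be $U_1$ with multiplication by $\delta_\xi\tau_2$ added
to $D_\xi$. By (\ref{classical}) it is the reduction of
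$V_{\Phi_1}(\tau_2)$ modulo $y$. The map $b\mapsto bw_2$, $b\in A_1$, is
$A_0$-linear and is the identity on $J_1$. Checking separately on $A_0$
and on $N_1$, we see that it embeds $U_1(\tau_2)$ in $U$, preserving the
operators and the pairing. Thus
\begin{align}
U&=U_1(\tau_2)\oplus W_2^0&&\text{over }\Q[q_1,q_2^{\pm1}],
\label{two}\\
U&=V_\cl(\tau_1+\tau_2)\oplus W_1^0\oplus W_2^0
&&\text{over }K=\Q[q_1^{\pm1},q_2^{\pm1}].\label{three}
\end{align}
These are decompositions as in Lemma \ref{split}, for $x_2$ and then for
$x_1$. The first summand of (\ref{three}) has generator $w_1w_2$, so
(\ref{three}) is symmetric in the two indices.

\smallskip
{\bf Step 2: a representative of $W_2$ without poles in $q_1$.}
Put $\eta=h_1+x_1-h_{F_1\vee F_2}\in A_0^1$. By (\ref{join}) we have
$\eta x_2=0$, so $\eta$ kills $W_2^0$.

Work with the Novikov variables of $L_2$, with $q_2$ inverted. Let $\Psi$
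be the product of the deformation $V_\cl(\tau_2)\oplus W_2$ of $U_2$. Pull
$W_2$ back by $q^\beta\mapsto u^{\beta(\eta)}q^\beta$, where $u$ is an
invertible auxiliary variable of degree 0. As $\eta$ kills $W_2^0$, the
result is still a deformation of $W_2^0$. So its sum with $V_\cl(\tau_2)$
has a product independent of $u$. For $u\in\Q^\times$ that product is
$\Psi$ with its variables rescaled. Hence $\delta_\eta\Psi=0$.

Let $W_2'(t)$ be the summand of $V_\Psi(t)$ lifting $W_2^0$, and put
$W_2'=W_2'(0)$. Then $W_2'\sim W_2$. The operator $\delta_\eta$ commutes
with $D_{x_2}$ on $V_\Psi(t)$, so $W_2'(t)$ is defined over the subring of
series involving only monomials with $\beta(\eta)=0$. In the variables of
$L$, the exponent of $q_1$ in such a monomial is
$$\beta(h_1+x_1)=\beta(h_{F_1\vee F_2})\ge0.$$
Thus $W_2'(t)$ involves no negative powers of $q_1$.

\smallskip
{\bf Step 3: a comparison.}
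Put $R_1=\Q[q_2^{\pm1}][[q_1]]$ and $K_1=\Q[q_2^{\pm1}]((q_1))$. Let
$\tau\in A_1\otimes R_1[[y]]$ have degree 1 and reduce to $\tau_2$ modulo
$y$. We claim that
\begin{equation}
\label{compare}
V_{\Phi_1}(\tau)\sim V_{\Phi_0}(\tau_1+\tau_2)\oplus W_1
\qquad\text{over }K_1[[y]].
\end{equation}
Indeed, the family $V_{\Phi_1}(u\tau)$ reduces to
$V_\cl(\tau_1+u\tau_2)\oplus W_1^0$, and it splits accordingly. The second
summand is a homotopy starting at $W_1$. The product of the first summand
is independent of $u$, and it is $\Phi_0$ at $u=0$. Now set $u=1$.

\smallskip
{\bf Step 4: existence.}
Let $\Phi$ be the product of the deformation
$$V_{\Phi_0}(\tau_1+\tau_2)\oplus W_1\oplus W_2$$
of (\ref{three}). It has coefficients in $K$. By (\ref{compare}), it is
also the product of the deformation $V_{\Phi_1}(\tau_2)\oplus W_2'$ of
(\ref{two}), which is defined over $R_1$. So $\Phi$ involves no negative
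powers of $q_1$. By symmetry it involves none of $q_2$. At $y=t=0$ it gives
the connection $U$, so it is classical at $q=t=0$, and hence at $q=0$.
Thus $\Phi$ is a solution for $L$.

By (\ref{two}), $\Phi$ is $F_2$-contractible. The connections $V_\Phi(0)$
and $V_{\Phi_1}(\tau_2)\oplus W_2'$ are homotopic over
$R_1[[y]]=\Q[q_2^{\pm1}][[q_1,y]]$. So are their first summands, whence
$\Phi\dn F_2=\Phi_1$. The same holds with the indices exchanged.

\smallskip
{\bf Step 5: uniqueness.}
Let $\widetilde\Phi$ also have the stated properties. By Lemma \ref{face},
its connection at $y=t=0$ is that of Step 1, formed with some nonzero
numbers $\tilde a_1,\tilde a_2$ in place of $a_1,a_2$. We mark the
resulting objects with a tilde.

The main summand of $V_{\widetilde\Phi}(0)$ for $F_2$ is
$V_{\Phi_1}(\tau)$ for some $\tau$. Modulo $y$ it is also
$\widetilde U_1(\tilde\tau_2)$, which comes from $\Phi_1$ with $q_1$
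rescaled. Apply the uniqueness in Proposition \ref{strong} over
$\Q[q_2^{\pm1}][[q_1]]$. It shows that $\tilde a_1=a_1$, that
$\tau\equiv\tilde\tau_2$ modulo $y$, and that the two identifications
agree. By symmetry $\tilde a_2=a_2$.

Thus $V_{\widetilde\Phi}(0)$ is a deformation of (\ref{three}). By
(\ref{compare}), its first two summands are equivalent to
$V_{\Phi_0}(\tau_1+\tau_2)$ and $W_1$ over $K_1$, and therefore over $K$.
By symmetry its third summand is equivalent to $W_2$. Hence
$\widetilde\Phi=\Phi$. \qed

\section{Proof of the existence theorem in genus zero}
\label{zero}

If $L$ is a chain, define $\Phi_L$ by (i). Then (ii) holds by Proposition
\ref{geom} of the appendix.

Otherwise choose $F_1,F_2$ as in section \ref{statement}. By induction,
$\Phi_{L_1}$ and $\Phi_{L_2}$ have the common blow-down $\Phi_{L_0}$.
Condition (ii) forces $\Phi_L$ to be the solution given by Theorem
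\ref{gluing}. We must check (ii) for any further removable element $G$.

Each $\Phi_L\dn F_i=\Phi_{L\sm F_i}$ is $G$-contractible, and at least one
$F_i$ differs from $G^-$. So $\Phi_L$ is $G$-contractible by Proposition
\ref{trans}(b). Using Proposition \ref{trans}(a) in both orders, we find
that $\Phi_L\dn G$ is $F_i$-contractible for $i=1,2$, with
$$(\Phi_L\dn G)\dn F_i=\Phi_{L\sm F_i}\dn G=\Phi_{L\sm\{F_i,G\}}
=\Phi_{L\sm G}\dn F_i.$$
The uniqueness in Theorem \ref{gluing}, applied to $L\sm G$, gives
$\Phi_L\dn G=\Phi_{L\sm G}$.

Finally, a realization of $L$ restricts to realizations of $L_1$ and
$L_2$. By Proposition \ref{geom} and induction, the quantum product of its
wonderful model has blow-downs $\Phi_{L_1}$ and $\Phi_{L_2}$. So this
product is $\Phi_L$.

\section{Higher genus}
\label{higher}

We first show that the absence of poles in Givental's formula is a
property of the connection alone. This is close in spirit to the Fock
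sheaf of \cite{CI}. For isolated singularities, the absence of poles was
proved by Milanov \cite{Mi}.

Let $V$ be a connection over $O$. From now on $\Xi$ acts faithfully and
contains the Euler derivation $E$ of $O$. Let $\cE$ be the action of $D_E$
on $H=V/zV$, and let $\operatorname{Gr}$ be the grading operator of $V$.
Then
$$\nabla=z(\operatorname{Gr}-n/2)-D_E$$
is $O$-linear, lifts $z^2\partial_z$, and is compatible with the pairing.

Suppose that $\cE$ has distinct eigenvalues $\lambda_i$ in an algebraic
closure $\Bbbk$ of the fraction field of $O$. Over $\Bbbk[[z]]$, the
operator $\nabla$ splits $V$ uniquely into orthogonal modules of rank one.
On a generator of norm 1 it acts by $-\lambda_i+zm(z)$ with $m$ odd, and
$m$ can be removed by a change of generator. So there is an orthonormal
basis with $\nabla f_i=-\lambda_if_i$, unique up to signs.

Choose a {\em frame}, that is, an identification $V=H[[z]]$ which is the
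identity modulo $z$ and makes the pairing independent of $z$. One obtains a
frame from any trivialization by taking a square root of the Gram matrix.
Call $v\in V$ {\em primitive} if $v(0)$ generates $H$ over the centralizer
of $\cE$ in $\operatorname{End}_OH$. Define $R$ and $v_i$ by
$R(-z)f_i(0)=f_i(z)$ and $v=\sum v_i(-z)f_i$. On the line spanned by
$f_i(0)$ consider the cohomological field theory
$$\omega^i_{g,k}=\sum_{m\ge0}\frac{v_i(0)^{2-2g-k-m}}{m!}\,
\pi_{m*}\prod_{j=k+1}^{k+m}\psi_j\bigl(v_i(0)-v_i(\psi_j)\bigr),$$
where $\pi_m$ forgets $m$ points. Put
$$\Omega^{V,v}=R\cdot\textstyle\bigoplus_i\omega^i,$$
where $R$ acts by the sum over stable graphs of \cite[\S2]{PPZ}, without
translation. By Galois invariance these classes have coefficients in the
fraction field of $O$.

We call $V$ {\em regular} if $\cE$ has distinct eigenvalues, $V$ has a
primitive vector $v$, and $\Omega^{V,v}_{g,k}$ has coefficients in $O$ for
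all $g$ and all $k\ge1$.

\begin{lm}
\label{regular}
Regularity does not depend on the frame or on the primitive vector. It
passes to orthogonal summands and is preserved by injective base change.
A sum of regular connections with no common eigenvalue is regular.
\end{lm}

\begin{proof}
The graph sum is a group action \cite[\S2]{PPZ}. So a change of frame
transforms $\Omega^{V,v}$ by a graph sum with coefficients in $O$.

Fix a frame, and let $w\in H[z]$ have indeterminate coefficients. As a
Taylor series in them,
$$\Omega^{V,v-w}_{g,k}=\sum_{m\ge0}\frac1{m!}\,\pi_{m*}
\Omega^{V,v}_{g,k+m}\bigl(\ldots,\psi w(-\psi),\ldots,\psi w(-\psi)\bigr).$$
For the $\omega^i$ this is the dilaton equation together with the
additivity of translations. In general it follows because translations
commute with the action of $R$ \cite[\S2]{PPZ}. (There translations are
divisible by $\psi^2$, to make the sums finite. The identities use only
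divisibility by $\psi$, and here each Taylor coefficient is a finite sum.)
So if $\Omega^{V,v}$ has coefficients in $O$, this Taylor series does too.

Let $d(w)\in O[w]$ be the determinant of the element of the centralizer
which takes $v(0)$ to $(v-w)(0)$. By its definition,
$\Omega^{V,v-w}_{g,k}=P(w)/d(w)^N$ for a polynomial $P$ over $\Bbbk$ in
finitely many coefficients of $w$. The Taylor series shows that $P$ is
defined over $O$. If $v-w$ is specialized to a primitive vector, $d(w)$
becomes a unit. This proves independence of $v$.

The last assertions follow because $\Omega^{V,v}$ commutes with injective
base change and with direct sums, and sums and projections of primitive
vectors are primitive.
\end{proof}

Let $\cV$ be a deformation over $K[[y,s]]$, with $s$ auxiliary, of an
initial connection of type (I). Write $\cV\cong V_\Phi(\rho)$, where $\Phi$
is a product over $K[[y]]$. Call $\cV$ {\em complete} if the vectors
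$\partial\rho/\partial s_j$ span $A\otimes K$ at $y=s=0$.

\begin{lm}
\label{transfer}
If $\cV$ is complete and regular, then $V_\Phi(t)$ is regular over
$K[[y,t]]$. The same holds for corresponding summands under Lemma
\ref{split}.
\end{lm}

\begin{proof}
By the implicit function theorem, the substitution
$\rho^*\colon K[[y,t]]\to K[[y,s]]$ has a left inverse $\sigma^*$. So it is
injective, and the eigenvalues of $\cE$ are distinct. The vector 1, or its
projection, is primitive. If $a/b$ is a coefficient of the resulting
classes, then $\rho^*a=c\,\rho^*b$ with $c\in K[[y,s]]$, by Lemma
\ref{regular}. Hence $a/b=\sigma^*c$.
\end{proof}

\begin{pr}
\label{nopoles}
For every $L$, the connection $V_{\Phi_L}(t)$ is regular over $\Q[[q,t]]$.
\end{pr}

Here and below we use the theorem of Givental and Teleman
\cite{Gi}, \cite[Theorem 1 and \S8]{Te}. A formal conformal Frobenius
manifold over an algebraically closed field of characteristic 0, whose
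Euler multiplication has distinct eigenvalues at the origin, is the genus 0
part of a unique homogeneous cohomological field theory with unit. That
theory is $\Omega^{V,1}$, computed in the flat frame.

\begin{proof}
If $L$ is a chain, its wonderful model has generically semisimple quantum
cohomology \cite{I1}. The eigenvalues of $\cE$ are then canonical
coordinates, so they are distinct. By the theorem just quoted,
$\Omega^{V,1}$ consists of Gromov--Witten classes, which have no poles.

Otherwise use the notation of section \ref{glue}, with
$\Phi_i=\Phi_{L_i}$. By induction the $V_{\Phi_i}(t)$ are regular, and so
are $W_1(t)$ and $W_2(t)$. With independent auxiliary points $s_i\in A_i$,
consider the deformations
\begin{gather}
V_\cl(\tau_2+s_0)\oplus W_2(s_2),\label{fam1}\\
V_{\Phi_0}(\tau_1+\tau_2+s_0)\oplus W_1(s_1)\oplus W_2(s_2),\label{fam2}\\
V_{\Phi_1}(\tau_2+s_1)\oplus W_2'(s_2),\label{fam3}
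\end{gather}
with coefficient rings $\Q[q_2^{\pm1}]$, $K$ and $R_1$ respectively. Their
products are $\Psi$, $\Phi_L$ and $\Phi_L$.

All three are complete. Indeed, $\partial\rho/\partial s_j$ is the image of
1, modulo $z$, under the operator of the connection along
$\partial/\partial s_j$. The coordinates of each $s_i$ act on one summand
only. There their operators span all multiplications, and so they span an
algebra containing every $C^0_\xi$. The vector 1 is cyclic for the
$C^0_\xi$, so their images span that summand.

Lemma \ref{transfer}, applied to the second summand of (\ref{fam1}), shows
that $W_2'(t)$ is regular. Its classes are killed by $\delta_\eta$, so it
is regular over the subring found in Step 2. Thus every summand of
(\ref{fam2}) and (\ref{fam3}) is an injective base change of a regular
connection. Different summands have no common eigenvalue, because modulo
$(y,s)$ the eigenvalues on the three parts of (\ref{three}) are 0, nonzero
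multiples of $q_1^{1/e_1}$, and nonzero multiples of $q_2^{1/e_2}$.

So $V_{\Phi_L}(t)$ is regular over $K[[y,t]]$ and over $R_1[[y,t]]$. Both
rings lie in $K_1[[y,t]]$. Hence the classes have coefficients in
$K[[y,t]]$ which involve no negative powers of $q_1$. By symmetry they
involve none of $q_2$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Since $\cE$ has distinct
eigenvalues, $\Phi_L$ is generically semisimple. Apply the theorem of
Givental and Teleman to $\Phi_L$ at $t+s$, with $s$ formal, over the
algebraic closure of the fraction field of $\Q[[q,t]]$. It shows that
$\Omega(t)=\Omega^{V_{\Phi_L}(t),1}$ is a homogeneous cohomological field
theory with unit, whose genus 0 part is $\Phi_L$. Its shift by $s$ is again
such a theory, and so equals $\Omega(t+s)$. The linear terms in $s$ give
$$\pi_{1*}\Omega_{g,k+1}(t)(\ldots,b)=\partial_b\Omega_{g,k}(t).$$
For $\xi\in A^1$, the derivation $\delta_\xi-\partial_\xi$ kills the matrix
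of $\nabla$, and hence kills $\Omega(t)$.

By Proposition \ref{nopoles} we may set $t=0$ and expand in powers of $q$.
(For $k=0$ use the unit axiom.) This defines $\Omega_{g,k,\beta}$.
Properties (1) and (3) have just been shown, and (2) follows from
homogeneity and (3).

Any other system with properties (1)--(3) and quantum product $\Phi_L$
becomes $\Omega(t)$ when shifted by $t$, by the same uniqueness theorem. By
section \ref{zero} this applies to the Gromov--Witten classes of any
wonderful model of $L$, which proves (4). \qed

\section{Examples}
\label{examples}

{\bf Example 1.} Take a matroid of rank 3 with $m$ flats of rank 2. Once
the flats of rank 1 are discarded, $L$ is realized by any $m$ distinct
points of $\bP^2$. So the theory is that of the plane blown up in $m$
points, whether or not the matroid is realizable. The Fano matroid gives
the theory of a del Pezzo surface of degree 2.

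{\bf Example 2.} Let $L$ have four elements $a,b,c,d$ of rank 2, five
distinct joins $a\vee b$, $a\vee c$, $a\vee d$, $b\vee c$, $b\vee d$ of
rank 3, and $c\vee d=\hat1$ of rank 4. This pattern occurs in the V\'amos
matroid. It has no realization: the lines $Z_c$ and $Z_d$ would lie in the
plane spanned by $Z_a$ and $Z_b$, and so they would meet. However, $L\sm c$
and $L\sm d$ are realizable. Theorem \ref{gluing} builds $\Phi_L$ from the
quantum products of these two threefolds, although the curves to be blown
up in their common blow-down are not disjoint.

{\bf Example 3.} For any $L$, the algebra $(A\otimes\Q[[q,t]],\star)$ is
free over a domain, has special fibre $A$, and has \'etale generic fibre.
Thus the Chow ring of every loopless matroid or polymatroid is a
smoothable Gorenstein algebra.

\section{Appendix: the geometric input}

The wonderful model $Y_L$ of a realization is obtained by blowing up the
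$Z_F$ in order of increasing dimension. Its cohomology ring is $A(L)$
\cite{DP}, and its first Chern class is $\kappa$. The class $h_F$ is the
pull-back of a hyperplane under projection from $Z_F$. So it is nef, and
every effective curve has a curve class in the sense of section
\ref{basic}.

By \cite[Theorem 1.3]{Li}, the blow-ups may be performed in any order whose
initial segments are closed under intersection, and all the centres are
smooth. For removable $F$, the map $Y_L\to Y_{L\sm F}$ is therefore the
blow-up of a smooth subvariety $Z$ of codimension $e_F+1\ge2$, with
exceptional divisor $x_F$.

Iritani's theorem \cite[Theorems 1.1 and 5.18]{I3} describes such a
blow-up $\varphi\colon\widetilde Y\to Y$ with exceptional divisor $D$.
Identify the Novikov monomial of a class $\beta$ on $\widetilde Y$ with
$Q^{\varphi_*\beta}\mathfrak q^{-D\cdot\beta}$, and adjoin an invertible
root of $\mathfrak q$. Then the quantum connection of $\widetilde Y$, with
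its pairing, is the orthogonal sum of a pull-back of the quantum
connection of $Y$ and of pull-backs of that of $Z$. The projection to the
first summand and its change of variables $\tau$ are homogeneous. At $Q=0$
and the origin of $H^*(\widetilde Y)$, one has
$\tau=\mathfrak q^{-1}[Z]+O(\mathfrak q^{-2})$.

In our notation $\mathfrak q=q_F$, and the identification of monomials is
that of section \ref{down}. By homogeneity the value of $\tau$ just given
has components only in codimension at least 2. So Lemma \ref{recog} gives
the following.

\begin{pr}
\label{geom}
For a realization of $L$ and a removable $F$, the quantum product of $Y_L$
is $F$-contractible, and its blow-down is the quantum product of
$Y_{L\sm F}$.
\end{pr}

\end{document}
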